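# Symplectic Calabi–Yau four-manifolds with $b_1>0$ are homeomorphic to torus bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Donaldson and Li conjectured that every minimal symplectic four-manifold of Kodaira dimension zero is diffeomorphic to the K3 surface, the Enriques surface, or a $T^2$-bundle over $T^2$. We prove this up to homeomorphism whenever $b_1>0$, with no assumption on the fundamental group. The main tool is an existence theorem for large families of pseudoholomorphic curves in an infinite cyclic cover.

## 1. Introduction

A closed connected symplectic four-manifold is minimal of Kodaira dimension zero exactly when $c_1$ is torsion. We call such a manifold *symplectic Calabi–Yau* (SCY). The known examples are the K3 surface, the Enriques surface and the orientable $T^2$-bundles over $T^2$. Conjecturally there are no others [Do, Li1]; see the survey [Li3]. To our knowledge, the best previous results are the following.

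* Bauer [Bau] and Li [Li2], extending Morgan–Szabó [MS], proved that every SCY has the rational homology of a known example.
* If $b_1=0$ and $\pi_1$ is residually finite, the manifold is homeomorphic to the K3 or Enriques surface [MS, Li1, FV].
* If $b_1>0$ and $\pi_1$ is *assumed* to be the group of an infrasolvmanifold, Friedl and Vidussi [FV] determined the homeomorphism type.
* The conjecture holds for manifolds with certain extra structures. Usher [Us] treated symplectic sums along surfaces of positive genus. Later work treated sums along spheres [Dor], mapping tori with prime fibre [LN], and certain finite symmetries [Ch].

None of these results determines the fundamental group of a general SCY, even when $b_1=4$.

**Theorem A.** *Every SCY with $b_1>0$ is homeomorphic to a $T^2$-bundle over $T^2$. In particular it is aspherical, its fundamental group is polycyclic, and it is homeomorphic to $T^4$ if $b_1=4$.*

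**Corollary B.** *Let $M$ be an SCY.*

1. *Either $M$ is homeomorphic to a known example, or $b_1(M)=0$ and $\pi_1(M)$ is an infinite group with no finite quotient of order greater than two. So the conjecture holds up to homeomorphism whenever $\pi_1(M)$ is residually finite.*
2. *For every prime $p$, $\dim H_1(M;\mathbb F_p)\le4$.*

The corollary follows because an SCY with $b_1=0$ has Euler characteristic $12$ or $24$, so its finite covers have degree at most two. Part 2 answers a question of Friedl and Vidussi [Li3, §4.2.2]. We do not obtain the classification up to diffeomorphism, and we do not exclude the second case in part 1.

**Outline.** Section 2 maps a finite cover of $M$ to a $T^3$-bundle over the circle by a mod 2 homology equivalence. Section 3 produces families of curves in an infinite cyclic cover. Sections 4 and 5 force these curves to separate repeatedly into three strands. The parts that join the strands use up all the genus allowed by adjunction, so the strands are cylinders. These cylinders sweep out the manifold, which determines its fundamental group (Section 6).

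Section 3 builds on Taubes's work [Ta], the index of Fadell–Rabinowitz [FR], and the idea of spectral sections [MP]. Finding genus zero curves by averaging is inspired by [CHP].

**Conventions.** A *curve* is a locally finite sum of irreducible $J$-holomorphic subvarieties with positive multiplicities, where $J$ is compatible with $\omega$. We use monotonicity of area, positivity of intersections, and compactness under local area bounds. Convergence is as currents and as sets, and it is smooth near smooth points of multiplicity one of the limit.

For a compact reduced curve $C$ that is smooth near its boundary, $\chi(C)$ denotes the Euler characteristic of its smoothing. When $c_1=0$, adjunction gives $C\cdot C=-\chi(C)$ for closed $C$. In general it shows that $\chi(C)$ is unchanged when $C$ is replaced by a nearby curve that is $C^1$-close near the boundary.

## 2. A homological model

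Let $M$ be an SCY with $b_1>0$ and put $G=\pi_1(M)$. By [Bau, Li2], $M$ and its finite covers have $\chi=\sigma=0$ and $b^+=b_1-1\in\{1,2,3\}$. Until Section 6 we replace $M$ by finite covers freely. So assume that $c_1=0$ integrally and that $b_1$ is maximal among finite covers.

**Lemma 2.1.** *Every finite cover of $M$ has $\dim H^1(\,\cdot\,;\mathbb F_2)\le4$.*

*Proof.* Let $k$ be this dimension. By Baraglia [Bar, Theorem 1.6], the mod 2 Seiberg–Witten invariant is a polynomial of degree at most $3-b^+=4-b_1$ on the affine space of spin structures. By Taubes [Ta], it is nonzero exactly on the $2^{b_1}$ spin structures that induce the canonical spin$^c$ structure. A nonzero polynomial of degree at most $4-b_1$ on $\mathbb F_2^k$ is nonzero at $2^{k-4+b_1}$ points or more. Hence $k\le4$. ∎

Finitely generated abelian-by-polycyclic groups are residually finite [Ja]. This has the following consequence.

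**(RF)** Suppose $G$ maps onto a polycyclic group $\pi$ with kernel $H$, and $\dim H_1(H;\mathbb F_p)\ge k$. Then a finite-index subgroup of $G$ maps onto $\mathbb F_p^k\times\pi'$, where $\pi'$ has finite index in $\pi$.

**Proposition 2.2.** *After passing to a finite cover, $G$ maps onto a group $\pi=\mathbb Z^3\rtimes_B\mathbb Z$ with $B\in SL_3(\mathbb Z)$.*

*Proof.* This is clear if $b_1=4$.

If $b_1=3$, the image of $\Lambda^2H^1\to H^2$ is isotropic, so it has dimension at most two. Thus $a_1a_2=da_3$ for rational forms, with $a_1,a_2$ closed and independent in cohomology. By Sullivan's theory, $G$ maps onto a lattice in $\mathrm{Nil}^3\times\mathbb R$.

If $b_1=2$ and $a_1a_2=da_3$, the classes of $a_1a_3$ and $a_2a_3$ span an isotropic space, so they are dependent. After a change of basis $a_1a_3=da_4$, and $G$ maps onto a lattice in $\mathrm{Nil}^4$. Both kinds of lattice have the required form.

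There remains the case $b_1=2$ with nonzero cup product. Let $V$ be the abelianization of $\ker(G\to\mathbb Z^2)$. The lattice $H_2/\text{torsion}$ has a hyperbolic basis $S,F$ of classes of positive area, with $a_1a_2$ dual to $dF$. Taubes's theorem and wall crossing [Ta, LL] give
$$\mathrm{Gr}(e)=\pm d\,e\cdot F\qquad(e^2\ge0,\ \omega(e)>0),$$
with a fixed sign.

*The size of $V$.* The class $S+F$ contains a connected symplectic surface of genus two and square two. Its first homology maps onto $H_1(M;\mathbb Z)$. Otherwise it would have two disjoint lifts to a finite cover, contradicting $b^+=1$. So $H_1$ of every finite cover is generated by four elements. By (RF), $\dim V/pV\le2$ for all $p$. Since $V$ is finitely generated over $\mathbb Z[\mathbb Z^2]$, it has finite torsion and rank at most two.

*Counting tori* (compare [IP]). A torus in class $S$ has nonzero degree over the Albanese torus. After passing to a cover we may therefore assume that $G\to\mathbb Z^2$ splits and $d=1$. Take $J$ generic. For a lattice $\Lambda\subset\mathbb Z^2$, let $n(\Lambda)$ be the signed number of tori of Albanese degree one in the corresponding cover. Summing over torsion classes gives $n(\Lambda)=\pm|V_\Lambda|$, where $V_\Lambda$ denotes coinvariants. Put $n=n(\mathbb Z^2)=2-\kappa-\kappa^{-1}$. Taubes's generating series is $\mathrm{Gr}(z)=1+nz/(1-z)^2$, so
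$$z\tfrac{d}{dz}\log\mathrm{Gr}=\sum c_jz^j,\qquad c_j=2-\kappa^j-\kappa^{-j}.$$
For every prime $p$ we claim
$$\sum_{[\mathbb Z^2:\Lambda]=p}n(\Lambda)=pn+c_p.\tag{2.1}$$
An embedded torus of degree $p$ contributes $\pm p$ to both sides. Consider a positive torus of degree one, $k$ of whose three double covers are negative. Its factor in Taubes's series is $(1-z)^{-1}$ times a series in $z^2$ beginning $1-kz^2$, and its odd covers are positive. It contributes $p+1$ to both sides for odd $p$, and $3-2k$ for $p=2$. Negative tori have the reciprocal factors. This proves (2.1). The action of the deck group also shows that $n(\Lambda)\equiv n\pmod p$ when the index $p$ is odd.

Suppose $|\kappa|=1$ for all these covers. Then $1\le n(\Lambda)\le4$. As $|V_\Lambda|$ does not decrease when $\Lambda$ shrinks, we may assume $n(\Lambda)$ is constant. Then (2.1) gives $c_2=c_3=n$. This is impossible, because $c_2=n(4-n)$ and $c_3=n(3-n)^2$. So we may assume $|\kappa|>1$.

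A lattice of index $p$ contains a vector $v\neq0$ of length $O(\sqrt p)$. If $v-1$ is invertible on $V\otimes\mathbb Q$, Cayley–Hamilton gives $|V/(v-1)V|\le e^{O(|v|)}$. The right side of (2.1) grows exponentially in $p$, so some $v\ne0$ has eigenvalue one.

Poincaré duality and universal coefficients over $\mathbb Q[\mathbb Z^2]$, with $\chi=0$, show that $V\otimes\mathbb Q$ is self-dual. None of its eigencharacters has finite order, since $b_1$ is maximal. Hence $V$ has rank two, with mutually inverse eigencharacters. After passing to a sublattice with basis $v,y$, the element $v$ acts trivially on $V$ and $y$ acts trivially on its torsion. Let $\lambda^{\pm1}$ be the eigenvalues of $y$, and let $c>0$ be the leading coefficient of their primitive integral quadratic polynomial.

For large $p$, every lattice of index $p$ other than $\langle v,y^p\rangle$ has $n(\Lambda)=\pm n$, hence $n(\Lambda)=n$. So (2.1) becomes
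$$\pm|\mathrm{Tors}\,V|\;c^p(\lambda^p+\lambda^{-p}-2)=2-\kappa^p-\kappa^{-p}.$$
By the Skolem–Mahler–Lech theorem, this holds along an arithmetic progression. The three exponentials on the left remain distinct there, so they match those on the right. Comparing products of their bases gives $c=1$. Thus $V/\text{torsion}\cong\mathbb Z^2$, and $G$ maps onto $(\mathbb Z^2\times\langle v\rangle)\rtimes\langle y\rangle$. ∎

Let $H=\ker(G\to\pi)$, let $N$ be the $T^3$-bundle over $S^1$ with group $\pi$, and let $f:M\to N$ be a classifying map.

**Lemma 2.3.** *We have $H_1(H;\mathbb F_2)=0$, and $f$ is a homology equivalence with coefficients in $(\mathbb Z/2^k)[\pi]$ for every $k$.*

*Proof.* Every finite-index subgroup of $\pi$ contains one whose mod 2 first Betti number is four. So (RF) and Lemma 2.1 give the first claim.

The ring $\mathcal R=\mathbb F_2[\pi]$ is a Noetherian domain, and $\mathrm{Ext}^i_{\mathcal R}(\mathbb F_2,\mathcal R)=0$ for $i<4$. Write $H_i=H_i(M;\mathcal R)$. Duality and universal coefficients give $H_3=H_4=0$ and embed $H_2\cong H^2$ in $\mathrm{Hom}(H_2,\mathcal R)$. The rank of $H_2$ is $\chi(M)=0$, so $H_2=0$. This is the case $k=1$, and the rest follows by induction. ∎

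In particular $\deg f$ is odd, and we orient $N$ to make it positive. On the finite covers induced from $N$, the map $f$ is a rational homology equivalence. The infinite cyclic covers of these, induced by $\pi\to\mathbb Z$, have finite mod 2 homology. Hence they have finite-dimensional real homology.

## 3. Curves in an infinite cyclic cover

Let $(X,\omega,J)$ be closed, with $c_1=0$, $\sigma=0$ and $[\omega]$ rational. Let $\tilde X$ be an infinite cyclic cover with $\dim H^2(\tilde X;\mathbb R)<\infty$. Let $\phi:\tilde X\to\mathbb R$ increase by one under the deck generator, with $Y=\phi^{-1}(0)$ a regular level.

Let $E\to X$ be a Hermitian line bundle and put $e=c_1(E)$. Assume that $e|_Y$ is a real multiple of $[\omega]|_Y$ and that $e\cdot\omega>1$. Write $\Theta_A=iF_A$, and write connections as $A_0+a$ with $\Theta_{A_0+a}=\Theta_{A_0}+da$.

Let $u=(A,\alpha)$ be a $C^1$ connection and section of $E$ over $\phi^{-1}[0,1]$. Say that $u$ is *$\varepsilon$-close* to a curve $C$ if:

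* $\Theta_A/2\pi-C$ has norm less than $\varepsilon$ as a functional on $C^1$ forms supported in this region;
* $|\nabla_A\alpha|<\varepsilon|\alpha|$ at every point at distance at least $\varepsilon$ from $C$.

Let $\mathcal U_\varepsilon$ be the open set of pairs that are $\varepsilon$-close to some curve in $\phi^{-1}(-1,2)$ which is dual to $e$ over $\mathbb R$ and has area at most $e\cdot\omega+1$ over $(0,1)$. For small $\varepsilon$ the circle acts freely by rotating $\alpha$. For any free circle space, $U$ denotes the rational Euler class on the quotient.

**Theorem 3.1.** *If $0<p<e^2/2$, then $U^p\ne0$ on $\mathcal U_\varepsilon/S^1$.*

Write spinors as $(\alpha,\beta)\in E\oplus(E\otimes K^{-1})$. Normalize the Seiberg–Witten quadratic map $q$, with values in real self-dual forms, by
$$\langle q,\omega\rangle=2(|\alpha|^2-|\beta|^2),\qquad |q(\Phi)|=\sqrt2|\Phi|^2.$$
If $D_A\Phi=0$, the Weitzenböck formula reads
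$$\tfrac12d^*d|\Phi|^2+|\nabla_A\Phi|^2=\langle\Theta_A^+,q(\Phi)\rangle+O(|\Phi|^2).\tag{3.1}$$

We first prove a local form of Taubes's convergence theorem.

**Lemma 3.2.** *On a relatively compact open set, suppose that $r\to+\infty$ and that $A$ and $\psi=(\alpha,\beta)$ satisfy*
$$D_A\psi=0,\qquad \Theta_A^+=r(\omega-q(\psi))+O(1),\qquad |\psi|^2\le1+O(1/r),$$
*with $\int(|\nabla_A\psi|^2+r^{-1}|\Theta_A|^2)$ bounded. Then a subsequence of $\Theta_A/2\pi$ converges to a curve $C$. Away from $C$, we have $\nabla_A\alpha\to0$ and $|\alpha|\to1$ locally in $L^2$.*

*Proof.* The curvature equation bounds $r\int|\beta|^4$ and $r\int(1-|\alpha|^2)^2$. In particular $\beta\to0$ in $L^2$.

Pair $\bar\partial_A\alpha+\bar\partial_A^*\beta=0$ with a cutoff times $\bar\partial_A\alpha$ and integrate by parts. The cutoff and Nijenhuis terms are $O(\|\nabla_A\alpha\|_2\|\beta\|_2)=o(1)$. The curvature term is a positive multiple of $r|\alpha|^2|\beta|^2$, up to $O(|\beta|)$. So $|\bar\partial_A\alpha|^2=|\bar\partial_A^*\beta|^2$ and $r|\alpha|^2|\beta|^2$ tend to zero locally in $L^1$. The Weitzenböck formula for $\beta$, with $\langle\Theta,\omega\rangle\ge4r|\beta|^2-O(1)$, then gives the same for $r|\beta|^4$.

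After a negligible rescaling, $|\alpha|\le1$. Put
$$\mathcal E_r=|\nabla_A\alpha|^2+\frac{|\Theta|^2}{4r}+r(1-|\alpha|^2)^2,\qquad j=\langle\nabla_A\alpha,i\alpha\rangle,\qquad \mathcal J=\Theta+dj.$$
Then $|\mathcal J|\le\mathcal E_r$. We use [PPS, Theorem 1.2(i)]: on a closed manifold, if $\int\mathcal E_r$ is bounded, a subsequence of $\mathcal J/2\pi$ converges to an integral cycle $C$ with $2\pi\,\mathrm{mass}(C)\le\liminf\int\mathcal E_r$. The same holds on any ball, by doubling the ball and approximating the doubled metric and fields by smooth ones.

Let $\Theta^\perp$ be the part of $\Theta^+$ orthogonal to $\omega$. Pointwise,
$$\mathcal E_r-\langle\mathcal J,\omega\rangle=2|\bar\partial_A\alpha|^2+\frac{(\langle\Theta,\omega\rangle-2r(1-|\alpha|^2))^2+2|\Theta^\perp|^2-*(\Theta\wedge\Theta)}{4r}.$$
All terms but the last tend to zero by the estimates above. For the last, write $\Theta=da$ locally in Coulomb gauge. Then $r^{-1/2}a$ is bounded in $H^1$. It tends weakly to zero because $\Theta=\mathcal J-dj$ is bounded as a distribution, so it tends to zero in $L^2$. Hence $r^{-1}\Theta\wedge\Theta=r^{-1}d(a\wedge\Theta)$ tends weakly to zero.

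Thus $\mathcal E_r\to2\pi\,\omega\wedge C$. The mass inequality shows that $C$ is calibrated by $\omega$, so it is a curve [RT]. Finally $j=\pm\frac12 d|\alpha|^2\circ J+O(|\bar\partial_A\alpha|)$ tends weakly to zero, so $\Theta/2\pi\to C$. ∎

*Proof of Theorem 3.1.* Fix a connection $A_0$ pulled back from $X$. Take $\rho$ large, then $n$ much larger, and put $W=\phi^{-1}[0,n]$. Bounds $O(\cdot)$ are independent of $\rho$ and $n$. Bounds $O_\rho(\cdot)$ are independent of $n$.

**Step 1: the linear curvature equation.** Let $\xi$ be an exact $L^2$ two-form on $\tilde X$. Let $g$ be a cutoff that varies only in collars of two integer levels. By Stokes's theorem,
$$\Big|\int g\,\xi\wedge\xi\Big|\le O(1)\int_{\text{collars}}|\xi|^2.\tag{3.2}$$
Indeed, we may use a controlled primitive on each collar, since changing it by a closed form does not change the boundary term.

A closed $L^2$ two-form is exact: its class lies in a finite-dimensional space and tends to zero under both positive and negative deck translations. So (3.2) shows that there is no nonzero closed self-dual $L^2$ form.

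On the $L^2$ closure of $d\Omega^1_c$ we have $\|\xi\|^2=2\|\xi^+\|^2$. Hence every self-dual $L^2$ form $\sigma$ equals $(\mathcal G\sigma)^+$ for a unique $\mathcal G\sigma$ in this closure. Off the support of $\sigma$, the form $\mathcal G\sigma$ is anti-self-dual. There (3.2) bounds the energy of a tail by the energy of its first collar, so $\mathcal G\sigma$ decays exponentially. Summing over unit intervals and using interior estimates, we find that $\mathcal G\sigma$ is bounded in $L^8$ over each unit interval by $O(\|\sigma\|_\infty)$.

**Step 2: the connection determined by a spinor.** Let $\Phi$ be a spinor on $W$ such that $|\Phi|^2$ has mean $\rho$. Put $q_\rho(\Phi)=\min(1,2\rho/|\Phi|^2)\,q(\Phi)$ and
$$\sigma=1_W\,(r\omega-\Theta_{A_0}^+-q_\rho(\Phi)),$$
with $r\in\mathbb R$ determined by $\int\sigma\wedge\omega=0$. Then $|r|\le\rho+O(1)$. Choose a $W^{1,8}$ primitive $a$ of $\mathcal G\sigma$ on $W$, linearly in $\sigma$, and put $A(\Phi)=A_0+a$. Thus
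$$\Theta_A^+=r\omega-q_\rho(\Phi),\qquad\int_W\Theta_A\wedge\omega=2\pi n\,e\cdot\omega.\tag{3.3}$$

Fix a space of closed forms on a collar $\mathcal C$ of $\partial W$ representing $H^1(\partial W;\mathbb R)$. We can choose $a$ so that $a=v+a'$ on $\mathcal C$, with $v$ in this space and $a'=O_\rho(1)$ in $W^{1,8}$. By Stokes's theorem, $\int_{\partial W}v\wedge\omega=O_\rho(1)$. After absorbing a bounded term in $a'$, we may assume that $v$ lies in
$$\mathcal H=\Big\{v:\int_{\partial W}v\wedge\omega=0\Big\}.$$
The form $v$ may be very large. By hypothesis, $\int_{\partial W}v\wedge e=0$ on $\mathcal H$. So Stokes's theorem also gives
$$\int_W\Theta_A\wedge\Theta_A=4\pi^2ne^2+O_\rho(1).\tag{3.4}$$

**Step 3: a boundary condition.** Let $B_v$ be the boundary Dirac operator of $A_0+v$. Choose its sign so that the Atiyah–Patodi–Singer condition is given by its negative spectral subspace. Let $\mathcal P\subset H^{1/2}(\partial W)$ be this subspace for $v=0$. By additivity of the index [BB], $D_{A_0}$ with boundary values in $\mathcal P$ has complex index $ne^2/2+O(1)$.

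For integral $v\in\mathcal H$, the operator $B_v$ is gauge equivalent to $B_0$, and the spectral flow between them is $\pm\int v\wedge e=0$. These $v$ are cocompact in $\mathcal H$. Hence there is $\lambda=O(1)$ such that, for all $v\in\mathcal H$, the projection of $\mathcal P$ to the spectral subspace of $B_v$ below $\lambda$ has index at most $-\dim\mathcal H$.

Among complex Fredholm operators of such an index, the noninjective ones have real codimension greater than $\dim\mathcal H$. Take a ball in $\mathcal H$ containing all the $v$ of Step 2. Apply general position locally on it, at spectral gaps in $(\lambda,\lambda+1)$. This gives a continuous family of finite-rank maps $K_v:\mathcal P\to H^{1/2}$ such that $1+K_v$, followed by projection below $\lambda+1$, is injective.

Let $g$ be smooth, equal to $1$ below $\lambda+1$ and to $0$ above $\lambda+2$. Put
$$T_v=g(B_v)(1+K_v):\mathcal P\to H^{1/2}.$$
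This is a continuous family of injective compact perturbations of the inclusion. Its values lie in the spectral subspace of $B_v$ below $\lambda+2$.

Suppose $D_A\Phi=0$ and $\Phi|_{\partial W}\in T_v\mathcal P$. The boundary term in the Weitzenböck formula is then at most $O(1)\|\Phi\|^2_{L^2(\partial W)}$. For smaller collars $\mathcal C_1\subset\mathcal C_2\subset\mathcal C$, the trace inequality gives
$$\|\nabla_A\Phi\|_{L^2(\mathcal C_2)}\le O_\rho(1)\|\Phi\|_{L^2(\mathcal C)}.$$
Divide $\mathcal C_2$ into $O_\rho(1)$ small cubes. Require $\Phi$ to have mean zero on each cube, in a local gauge that removes $v$. By the Poincaré inequality, $\|\Phi\|_{L^2(\mathcal C_2)}$ is then as small a multiple of $\|\Phi\|_{L^2(\mathcal C\setminus\mathcal C_2)}$ as we wish. Put $W'=W\setminus\mathcal C_1$. By interior estimates we can arrange
$$\sup_{\partial W'}|\Phi|\le\tfrac12\sup_{W'}|\Phi|.\tag{3.5}$$

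**Step 4: solutions.** On the unit sphere of $H^1(W)\oplus\mathcal P$, consider the equations
$$D_A\Phi=0,\qquad\Phi|_{\partial W}=T_vb,$$
together with the mean-zero conditions. Here $A$ and $v$ are obtained by rescaling $\Phi$ as in Step 2. For any connection arising in Step 2, solutions on the sphere have $\|\Phi\|_2$ bounded below. So we may cut off the dependence of $A$ on $\Phi$ near $\Phi=0$.

The equations are an equivariant compact perturbation of a complex linear Fredholm operator of index $I=ne^2/2-O_\rho(1)$. By the circle Borsuk–Ulam theorem [FR] and finite-dimensional approximation, the solution set $\mathcal M$ is compact and $U^{I-1}\neq0$ in the Čech cohomology of $\mathcal M/S^1$. From now on we rescale solutions so that $|\Phi|^2$ has mean $\rho$.

**Step 5: estimates.** By (3.1) and (3.3), $|\Phi|^2$ is subharmonic where it exceeds $|r|+O(1)$. So (3.5) gives $|\Phi|^2\le|r|+O(1)<2\rho$ on $W'$. The truncation is therefore inactive there, and
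$$\operatorname{sgn}(r)\langle\Theta_A,\omega\rangle\ge-O(1).\tag{3.6}$$
Integrate (3.1) with a cutoff and use (3.3). The collars contribute $O_\rho(1)$, so
$$\int_{W'}(|\nabla_A\Phi|^2+|\Theta_A^+|^2)=2\pi rn\,e\cdot\omega+O(\rho n)+O_\rho(1)=O(\rho n).$$
By (3.4), also $\int_{W'}|\Theta_A|^2=O(\rho n)$. Since $|q(\Phi)|$ has mean $\sqrt2\rho$, we obtain $|r|=\rho+O(\sqrt\rho)$.

By averaging and (3.6), every solution has an integer $2\le j\le n-3$ with
$$\frac{\operatorname{sgn}r}{2\pi}\int_{\phi^{-1}[j,j+1]}\Theta_A\wedge\omega<\operatorname{sgn}(r)\,e\cdot\omega+1,\qquad\int_{\phi^{-1}[j-1,j+2]}(|\nabla_A\Phi|^2+|\Theta_A|^2)<O(|r|).$$
Let $\mathcal M_j$ be the open set where these inequalities hold. Lemma 3.2 applies there to $\psi=\Phi/\sqrt{|r|}$ as $\rho\to\infty$.

If $r<0$, apply the lemma to $(-\omega,-J)$, which changes $\Theta_A$ by a fixed exact form on $X$. It gives a curve of area at most $1-e\cdot\omega<0$, which is absurd. So $r>0$ for large $\rho$. By (3.6), limit curves have area at most $e\cdot\omega+1$ over $(j,j+1)$.

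**Step 6: restriction to one interval.** Since $np<I$ for large $n$, we have $U^p\ne0$ on some $\mathcal M_j/S^1$. Translate so that $j=0$.

On a compact domain slightly larger than $\phi^{-1}[0,1]$, write $A=A_0+a_1+a_2$ with $a_1$ closed and $a_2$ coexact. Mollify $a_2$, and mollify the first component $\alpha$ of $\psi$ using parallel transport for $A_0+a_1$. This operation is continuous and gauge equivariant.

Consider any sequence with $\rho\to\infty$, and change gauge so that $a_1$ is harmonic and bounded. Since $\Theta=\mathcal J-dj$, the form $a_2$ is bounded in $L^{5/4}$, and $\alpha$ is bounded in $W^{1,1}\cap L^\infty$. A subsequence converges, weakly for $a_2$ and strongly for $\alpha$. Off the limit curve, the limit is a smooth connection with a parallel unit section. These limits form a compact family. So for a small enough mollification radius, and then large enough $\rho$, the operation maps $\mathcal M_j$ equivariantly into $\mathcal U_\varepsilon$. ∎

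## 4. Area, charge and genus

### 4.1 Coordinates

Return to $f:M\to N$, and perturb $\omega$ to a rational class. This class is pulled back from the aspherical manifold $N$, so there are no holomorphic spheres. By adjunction and positivity of intersections, every closed curve in a cover of $M$ satisfies
$$C\cdot C\ge-\chi(C_{\rm red})\ge0.\tag{4.1}$$

The class on $N$ has nonzero square, so it restricts to a nonzero $B$-invariant class on $T^3$. The kernel of this restriction is spanned by a primitive $x\in\mathbb Z^3$ with $Bx=x$. Put $\Gamma=\pi/\langle x\rangle=\mathbb Z^2\rtimes\langle\tau\rangle$. Let $\hat M\to S^1\times\mathbb R^2\times\mathbb R$ be the lift of $f$ to the $\Gamma$-covers.

Write $(h,\phi):\hat M\to\mathbb R^2\times\mathbb R$ for the last two components, called the *position*. This map is a quasi-isometry for a $\Gamma$-invariant metric $|\cdot|_s^2+ds^2$. We may assume that the origin is a regular value of $f$, and that the level $\phi=0$ is regular and has connected image in $M$. For large $L$ put
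$$\tilde M=\hat M/\mathbb Z^2,\qquad\tilde X=\hat M/L\mathbb Z^2,\qquad T_L=\mathbb R^2/L\mathbb Z^2.$$
From now on, bounds $O(1)$ are independent of $L$.

Consider the classes $\gamma\in H_1(\hat M;\mathbb Z)$ that are fixed by some element of $\Gamma\setminus\mathbb Z^2$. The transfer of $x$ is one of them. Let $\delta$ be the least positive integer such that $f_*\gamma=\delta x$ for such a class. Joining successive translates of this $\gamma$ gives a periodic, locally finite two-cycle $S\subset\hat M$.

Let $P$ be a two-chain in $\tilde X$ running from level $s$ to level $s'$, with boundary of length $O(1)$. Its boundary loops are null-homotopic in $T_L$, so $h|_P$ has a degree. Define the *degree* $d(P)$ and the *charge* $\mu(P)$ by
$$f_*[\text{slice of }P]=d(P)\,\delta x,\qquad\mu(P)=\frac{\delta\,\deg(h|_P)}{\deg f}.$$
Both take values in discrete sets independent of $L$.

Up to an exact form on $M$, we have $\omega=c\,h^*\mathrm{vol}+d\phi\wedge f^*\xi$, where $\xi$ is a linear one-form on each fibre $T^3$. After choosing orientations and rescaling $\omega$, Stokes's theorem gives
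$$\int_P\omega=d(P)(s'-s)+\mu(P)\,\mathfrak a+O(1),\tag{4.2}$$
where $\mathfrak a$ is a positive constant times $L^2$. The same formula holds in $\hat M$, with $\mu=0$.

Intersections in $S^1\times T_L\times\mathbb R$ are easy to compute. Up to homology, $f_*P$ is the sum of a closed class and a chain $S^1\times(\text{paths})$ of total weight $d(P)\delta$. Two closed classes have intersection zero, and the paths can be chosen disjoint. A closed class meets $S^1\times(\text{a path crossing all levels})$ in its degree over $T_L$. Therefore
$$f_*P\cdot f_*S=\deg f\cdot\mu(P),\qquad f_*P_1\cdot f_*P_2=\deg f\cdot(d_1\mu_2+d_2\mu_1).\tag{4.3}$$
Here $P_1,P_2$ run between the same levels, and the boundary of each chain is far from the other chain. Likewise, if $P$ is closed up in a finite quotient of $\tilde X$, its square is $2d(P)\mu(P)$.

**Lemma 4.1.** *For each $k$ there is $D$, independent of $L$, with the following property. Let $P_1,P_2$ be locally finite integral two-chains in $\tilde X$, one of them compact. If the boundary of each is at distance greater than $D$ from the other, then*
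$$\deg f\cdot(P_1\cdot P_2)\equiv f_*P_1\cdot f_*P_2\pmod{2^k}.$$

*Proof.* By Lemma 2.3, $f$ is a homotopy equivalence of finite free chain complexes over $(\mathbb Z/2^k)[\pi]$. Let $g$ be a homotopy inverse of $f^*$. On every intermediate cover, $g$ and the homotopy move supports by a uniformly bounded distance.

Let $u_i$ be a cochain dual to $P_i$. Then $u_i-f^*gu_i$ is the coboundary of a cochain near $P_i$, plus a cochain near $\partial P_i$. These terms do not affect the pairing, so $P_1\cdot P_2\equiv\deg f\int gu_1\cup gu_2$. Up to terms of the same kind, $f_*P_i$ is dual to $\deg f\cdot gu_i$. ∎

We use the lemma twice, each time with $k$ independent of $L$. Fix one $D$ for both uses.

### 4.2 Elementary pieces

Let $C\subset\tilde X$ be a curve of degree three over an interval. Call an integer $j$ *thin* if $C$ has area at most $30$ over $[j-1,j+2]$. For each thin $j$, choose a regular level in $(j,j+1)$ whose slice has length $O(1)$. By monotonicity, that slice is covered by $O(1)$ unit balls.

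These levels cut $C$ into *elementary pieces*. A piece of length $\ell$ in the $\phi$-direction has area at least $10\ell-O(1)$. So (4.2) gives
$$7\ell\le\mu\,\mathfrak a+O(1).\tag{4.4}$$

**Lemma 4.2.** *For large $L$, an elementary piece has $\mu=0$ or $\mu\ge1$. If $\mu=0$, its length and area are $O(1)$.*

*Proof.* By (4.2) and (4.4), we need only exclude $0<\mu<1$. In that case the piece $P$ has area $O(L^2)$. Consider the $L^2$ translates $S_g$ of $S$ in $\tilde X$. Represent $S$ by a periodic closed form supported near it. The integrals of its translates over $P$ have absolute values summing to $O(L^2)$.

Only $O(1)$ translates pass within distance $D$ of $\partial P$. So some other translate has $|P\cdot S_g|$ bounded independently of $L$ and $D$. By (4.3) and Lemma 4.1 with $k$ large, $\mu=P\cdot S_g$, which is an integer. ∎

An *uncharged stretch* is a union of consecutive pieces of charge zero. Fix $b$ so that every uncharged stretch has area at most $b$ over each unit interval.

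### 4.3 Bounded curves

A *bounded curve* is a nonzero curve in $\hat M$ with area at most $b$ over each unit interval. By (4.2), its area over $[s,s']$ is $d(s'-s)+O(1)$. It therefore has no compact components, and $d>0$ by monotonicity.

The same area formula shows that degree cannot increase in a limit. If two limits are taken about points at the same level whose distance tends to infinity, the sum of their degrees obeys the same bound. These remarks also apply to curves defined over intervals that exhaust $\mathbb R$.

Let $\mathcal A$ be the set of bounded curves of degree one. Let $\mathcal A_0\subset\mathcal A$ consist of the embedded cylinders.

**Lemma 4.3.** *Every bounded curve has degree at least one. Every $Z\in\mathcal A$ is irreducible and reduced, and outside a compact set it consists of two embedded half-cylinders, one going up and one going down. Both $\mathcal A$ and $\mathcal A_0$ are compact modulo $\mathbb Z^2$.*

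*Proof.* Take a bounded curve of least degree. Its slices have bounded diameter, since otherwise we would obtain two nonzero limits. Translate slices of bounded length into a fixed compact set. Two of them are homologous, so the slice class is fixed by an element of $\Gamma\setminus\mathbb Z^2$. The definition of $\delta$ gives $d\ge1$. It follows that members of $\mathcal A$ are irreducible and reduced, and that $\mathcal A$ is compact modulo $\mathbb Z^2$.

Let $Z\in\mathcal A$. A sequence of translates of its upper part converges to a member of $\mathcal A$, smoothly near a regular level. The part of $Z$ between two late terms can thus be closed up in some $\hat M/\langle g\rangle$. The result is a reduced closed curve for a nearby almost complex structure. Its square is zero, as we see by embedding it in a finite cover of $M$ and applying $f$. By adjunction it is a disjoint union of embedded tori.

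So these parts of $Z$ are smooth and have Euler characteristic zero, and the same holds going down. Hence $Z$ has finite topology and finitely many singular points. Each end has degree at least one, so there is exactly one end in each direction.

Choose a compact *core* $Z^0\supset Z\cap\phi^{-1}[-1,1]$ whose complement consists of the two half-cylinders. Then $\chi(Z^0)\le0$, with equality exactly when $Z\in\mathcal A_0$. Nearby curves have corresponding cores with the same $\chi$. So $\mathcal A_0$ is closed. ∎

### 4.4 Three separated strands

Let $R_0$ and $\varepsilon_1>0$ be given. For each $Z\in\mathcal A$, choose a core and a small neighbourhood of $Z$ in the topology of local convergence. Require that:

* curves in the neighbourhood have a corresponding core with the same $\chi$;
* they are $C^1$-close to the half-cylinders of $Z$ until well beyond distance $D$ from the core;
* if $Z\in\mathcal A_0$, they lie within $\varepsilon_1$ of $Z$ over $[-R_0-1,R_0+1]$.

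Finitely many of these neighbourhoods cover $\mathcal A$ modulo $\mathbb Z^2$. Call them *types*.

Suppose $[s-R,s+R]$ lies in an uncharged stretch of $C$. A *strand at $s$* is a connected component of $C$ over this interval that meets $\phi^{-1}[s-R_0-1,s+R_0+1]$. Its diameter is $O(R)$, so it lifts to $\hat M$ when $L\gg R$. By compactness and Lemma 4.3, we can fix $R$, independently of $L$, so that:

* every strand has degree at least one;
* every strand of degree one at an integer level has a type, after translation.

The degrees of the strands at $s$ sum to three.

**Proposition 4.4.** *For large $L$ there is $n_0$ with the following property. Let $y_0<\dots<y_{n_0}$ be integers, with each $[y_i-R,y_i+R]$ in an uncharged stretch and with charge one between consecutive $y_i$. Suppose that at each $y_i$ there are three strands, at mutual distances greater than $D$. Then at some $y_i$ all three strands have types belonging to $\mathcal A_0$.*

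*Proof.* Remove the three cores at each $y_i$. Let $P$ be the part of $C$ between two consecutive triples of cores. It has charge one and six boundary circles.

*The support of $P$ is connected.* Otherwise $P=P_1+P_2$, with disjoint nonempty supports and degrees $(d_1,d_2)=(0,3)$ or $(1,2)$. All the charge lies in one elementary piece, whose length is at most $\mathfrak a/7+O(1)$. Since area is nonnegative, (4.2) gives $\mu_i\ge-\frac12$. Also $\mu_1+\mu_2=1$.

If $d_1=1$, then $d_1\mu_2+d_2\mu_1=1+\mu_1$. If $d_1=0$, this quantity is $3\mu_1$, and $\mu_1>0$ because $P_1$ is closed. In both cases it lies in $(0,5)$. Since $P_1\cdot P_2=0$, this contradicts (4.3) and Lemma 4.1 with $2^k>5\deg f$.

*The smoothing of $P_{\rm red}$ has positive genus.* Otherwise its first homology is generated by its boundary circles. Then $h$ is null-homotopic on the support of $P$, and the charge is zero.

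A connected surface of positive genus with six boundary circles has $-\chi\ge6$. So $-\chi(P_{\rm red})\ge6$.

Modulo $\tau$, there are finitely many triples of translated types in $\tilde X$. If $n_0$ exceeds their number, two levels $y_i$ and $y_{i+n}$ have the same triple. Close up the part of $C$ between them, along the lower circles of the cores. The result has degree three and charge $n$, hence square $6n$. By (4.1),
$$6n\ge6n-\sum_{\text{cores}}\chi(\text{core}).$$
So every core involved has $\chi=0$. ∎

## 5. The cylinders sweep out the manifold

Put $\nu=\pi_1(\tilde M)$. Let $\nu_\pm\subset\nu$ be the images of the fundamental groups of $\{\pm\phi\ge0\}$. Let $\mathcal W\to\tilde M$ be the covering space given by the $\nu$-set
$$\nu\times\nu/\nu_+\times\nu/\nu_-,$$
where $\nu$ acts on the first factor by conjugation.

Each cylinder $Z\in\mathcal A_0$ has a canonical lift to $\mathcal W$. The first coordinate is the generator $\gamma$ of $\pi_1(Z)$ with $f_*\gamma=\delta x$. The other two are given by paths along $Z$ to its two ends. These lifts depend continuously on $Z$.

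**Proposition 5.1.** *Some point of $\nu\times\nu/\nu_+\times\nu/\nu_-$, whose first coordinate $\gamma$ satisfies $f_*\gamma=\delta x$, has finite orbit.*

To separate three strands we need to choose a point as a function of their centre of mass.

**Lemma 5.2.** *There are $\eta>0$ and a continuous map $\zeta:\mathbb R^2\times\mathbb R\to\mathbb R^2/\mathbb Z^2$ such that the points*
$$\zeta(w,s)\qquad\text{and}\qquad j\zeta(w,s)-w\quad(1\le j\le2\delta)$$
*are all at distance at least $\eta$ from $0$ in the metric $|\cdot|_s$.*

*Proof.* The forbidden values of $\zeta$ are $0$ and the solutions of $j\zeta=w$. They are distinct unless $w$ lies over a certain finite set of torsion points.

Take thin disjoint tubes about the corresponding lines $\{w_0\}\times\mathbb R$. On them, let $\zeta$ be a vector of small fixed length, much larger than the radius of the tubes. Outside the tubes, the complements of small discs about the forbidden values form a bundle with connected fibres. All radii can be chosen uniformly, by periodicity.

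The complement of the tubes deformation retracts onto their boundaries together with a tree of arcs joining them. The section extends over the arcs because the fibres are connected, and then over the whole complement by homotopy lifting. ∎

*Proof of Proposition 5.1.* Suppose that all such orbits are infinite.

**Step 1: choices.** Consider the points of $\mathcal W$ that lie over $f^{-1}(\text{origin})\subset\tilde M$ and are within distance one of a lifted cylinder. By compactness of $\mathcal A_0$, they form a finite set. For each of them, choose a loop in $\tilde M$ that transports it out of this set.

Let $\mathcal B(s)\subset\tilde X$ be the set of points whose position is within $R_0$ of $(0,s)$, and define $\mathcal B'(s)$ using $R_0+1$. Choose $R_0$, independently of $L$, so that the lifts of these loops starting over the origin lie in the interior of $\mathcal B(0)$.

For an integer $y$, call a pair $u=(A,\alpha)$ *good at $y$* if it is $\varepsilon$-close to a curve $C$ that is uncharged near $y$ and for which $C\cap\mathcal B'(y)$ lies within $\varepsilon_1$ of a cylinder in $\mathcal A_0$. The zeros of $\alpha$ in $\mathcal B(y)$ then inherit a lift to $\mathcal W$.

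For small $\varepsilon_1$ and $\varepsilon$, this lift is independent of the choices. Otherwise a limit would give two cylinders that share a piece of a curve but have different lifts. Such cylinders coincide by unique continuation. Fix such an $\varepsilon_1$.

Next choose $R$ as in §4.4, then $L$ large, then $n_0$ as in Proposition 4.4. Choose a multiple $m$ of $\delta$ much larger than $n_0\deg f$. Choose a sufficiently divisible even integer $\Lambda_0\ge100m\mathfrak a$, and put $\Lambda=(m-4)\Lambda_0$.

The cycle $S$ closes up in $X=\tilde X/\tau^\Lambda$, where $S^2=0$ and $\omega(S)=\Lambda$. Let $F$ be a closed integral two-cycle in $\tilde X$ of charge $m$, obtained by transfer from a torus in $T^3$. The class $e$ dual to $3S+F$ satisfies
$$e^2/2=3m,\qquad e\cdot\omega=3\Lambda+m\mathfrak a.$$
On a level set, both $e$ and $[\omega]$ are multiples of $h^*\mathrm{vol}$. Apply Theorem 3.1 to $\phi/\Lambda$, with $\varepsilon$ chosen last. It gives a space $\mathcal U$ of pairs over $[0,\Lambda]$ on which
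$$U^{3m-1}\neq0.\tag{5.1}$$

Every $u\in\mathcal U$ is close to a curve $C$ of degree three and area at most $3\Lambda+m\mathfrak a+1$. Below, $C$ denotes any such curve. By (4.2) and (4.4), its total charge is at most $m$. Its charged pieces, together with the two intervals beyond its outermost thin levels, have total length at most $m\mathfrak a\le\Lambda_0/100$.

Call the levels $j\Lambda_0$, for $1\le j\le m-5$, *slots*. Call the levels $(j+\frac12)\Lambda_0$ *midpoints*.

**Step 2: labelling the uncharged stretches.** Integrate $\Theta_A\wedge\omega/2\pi$ against a cutoff that equals one over $[s-4R,s+4R]$ and vanishes at distance one from it. Let $\theta(u,s)\in[0,1]$ be a continuous function of this integral, equal to $1$ below $25R$ and to $0$ above $26R$. Cut $\theta$ off within distance $6R$ of the ends of $[0,\Lambda]$.

Call $s$ *calm* if $\theta(u,s)>0$. Then, for $R$ large, there are thin levels on both sides of $[s-R-1,s+R+1]$, and the area between them is much less than $\mathfrak a$. So this interval lies in an uncharged stretch. Conversely, (4.2) shows that $\theta(u,s)=1$ if $[s-6R,s+6R]$ lies in an uncharged stretch.

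By (4.2), the charge between two calm levels is determined by $u$ and is locally constant. A *labelling* assigns to each calm level an element of $\frac1{\deg f}\mathbb Z/(m+2)\mathbb Z$, with differences equal to these charges. Labelled pairs form a finite cover of $\mathcal U$. Replace $\mathcal U$ by this cover, which preserves (5.1).

The *index* of a calm level is the integer part $k\in\mathbb Z/(m+2)$ of its label. A nonzero charge between calm levels lies in $[1,m]$. So calm levels with the same index lie in the same uncharged stretch.

Let $O_k$ be the open set of pairs that have a calm level of index $k$. On $O_k$, the measure $\theta\,ds$ on these levels has continuous mass $M_k$ and continuous barycentre $b_k$. Choose a continuous function $s_k$ of $(M_k,b_k)$ such that:

* $|s_k-b_k|\le M_k/2$;
* $s_k=y$ whenever $M_k\ge\Lambda_0/2$ and $b_k$ is within $\Lambda_0/16$ of a midpoint $y$.

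The first condition puts $s_k$ in the closed convex hull of the calm levels of index $k$. So the strands at $s_k$ are defined.

**Step 3: the centre of mass.** Let the strands at $s_k$ have degrees $d_i$ and positions $z_i\in T_L$. The positions are defined up to $O(R)$, and so is $\sum\delta d_iz_i\in T_L$.

Up to $O(R)$, this sum is independent of $C$ and stable under small changes of $u$. Indeed, the degree of an isolated cluster of strands is a discrete quantity obtained by integrating a test form. A partition of unity therefore gives a continuous map $O_k/S^1\to T_L$ within $O(R)$ of the sum.

*This map is null-homotopic.* Take a generic loop $u_t$ in $O_k$. The zeros of $\alpha_t$ on the moving level $s_k(u_t)$ sweep out a two-cycle in $\tilde X$. Its class is the cap product of $c_1(E)$ with a class in $H_4(\tilde X)=0$, so it vanishes.

On the other hand, these zeros lie near the strands. In each cluster they have the same degree as the strands, by the Poincaré–Lelong formula and the definition of closeness. So the image of the cycle in $H_2(S^1\times T_L)$ has $H_1(S^1)\otimes H_1(T_L)$-component equal to $x\otimes[\text{the loop }\sum\delta d_iz_i]$. That loop is therefore trivial.

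We obtain a continuous map $w_k:O_k/S^1\to\mathbb R^2$ with
$$Lw_k=\sum\delta d_iz_i+O(R)\quad\text{in }T_L.\tag{5.2}$$
Put $\zeta_k=\zeta(w_k,s_k)$. Obtain $\zeta_k'$ by adding to $\zeta_k$ a vector of length $\eta/3\delta$ that depends continuously on $s_k$.

**Step 4: open sets on which $U$ vanishes.** Let $Q$ be a closed oriented surface mapping to $O_k/S^1$. Let $\mathbf n:Q\to S^1\times T_L\times(0,\Lambda)$ be null-homotopic. After perturbation, the pairs $(u,q)$ with $f(q)=\mathbf n(u)$ form a surface of degree $\deg f$ over $Q$. Its image in $\tilde X$ is null-homologous, so $c_1(E)$ vanishes on it. Counting the zeros of $\alpha$ on this surface with signs gives
$$\#\{(u,q):f(q)=\mathbf n(u),\ \alpha_u(q)=0\}=\pm\deg f\,\langle U,Q\rangle.\tag{5.3}$$

Define three families of invariant open sets.

* $O^1_k$ consists of those $u\in O_k$ for which one of the following holds: $\alpha$ has no zero in $\mathcal B(s_k)$; or $s_k$ equals a midpoint $y$ on a neighbourhood of $u$, and $u$ is good at $y$.
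* $O^2_k$ consists of those $u\in O_k$ for which $\alpha$ has no zero on $f^{-1}(0,L\zeta_k,s_k)$.
* $O^3_j$ consists of those $u$ for which the $j$th slot is calm, say of index $k$, and $\alpha$ has no zero on $f^{-1}(0,L\zeta_k',s_k)$.

The maps $(\zeta_k,s_k)$ and $(\zeta'_k,s_k)$ factor through $\mathbb R^2\times\mathbb R$. So (5.3) shows that $U$ vanishes on $O_k^2$. It also vanishes on $O^3_j$, where the index $k$ is locally constant.

For $O_k^1$, take $\mathbf n=(0,0,s_k)$. Only the second alternative contributes to (5.3). For each midpoint $y$, the set
$$\{(u,q):u\in Q,\ s_k(u)=y,\ q\in\operatorname{int}\mathcal B(y),\ \alpha_u(q)=0\}$$
is generically an oriented four-manifold, and it maps properly to $\operatorname{int}\mathcal B(y)$. By Step 1, this map lifts to the pullback of $\mathcal W$.

The local degree of the lift is constant on each component of that covering space. Every point over $f^{-1}(0,0,y)$ in the image is joined, by a translate of a path from Step 1, to a point outside the image. So all the local degrees vanish. The count in (5.3) is a signed sum of these degrees. Hence $U$ vanishes on $O_k^1$.

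**Step 5: the contradiction.** We have defined $2(m+2)+(m-5)=3m-1$ open sets on which $U$ vanishes. If they covered $\mathcal U$, then $U^{3m-1}$ would vanish. By (5.1), some $u$ lies in none of them. Let $C$ be a curve close to it.

Suppose $u\in O_k$. Since $u\notin O^1_k\cup O_k^2$, there are strands at $s_k$ within $O(R)$ of $0$ and of $L\zeta_k$. If these were the only strands, (5.2) would give $w_k=j\zeta_k+O(R/L)$ with $\delta\le j\le2\delta$, contrary to Lemma 5.2. So there are three strands, each of degree one.

The third position satisfies $\delta z_3=Lw_k-\delta L\zeta_k+O(R)$. By Lemma 5.2 with $j=\delta$ and $j=2\delta$, it is at distance at least $\eta L/\delta-O(R)$ from the other two. Thus the three strands are far apart, and none of them is near $L\zeta'_k$.

Since $u\notin O_j^3$, it follows that no slot is calm. So each of the $m-5$ slots has its own charged piece within distance $6R$. The total charge is at most $m$. Hence the charge between the two midpoints adjacent to a slot is exactly one, except at $5\deg f$ slots at most.

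Since $m$ is large, there are $n_0+2$ consecutive slots with no exception among them. Let $y$ be a midpoint between two of these. Its uncharged stretch ends within $\Lambda_0/50$ of each adjacent slot, so $s_k=y$ on a neighbourhood of $u$, where $k$ is the index of $y$.

Proposition 4.4 applies to these $n_0+1$ midpoints. At one of them, the strand near $0$ is within $\varepsilon_1$ of a cylinder, and it is the only strand meeting $\mathcal B'(y)$. So $u$ is good at $y$, and $u\in O_k^1$. This is a contradiction. ∎

## 6. Proof of Theorem A

By Proposition 5.1, the subgroups $\nu_\pm$ have finite index in $\nu$. There is also $\gamma\in\nu$, with $f_*\gamma\ne0$, whose centralizer has finite index.

The conjugates of $\nu_+$ by powers of a lift of $\tau$ are nested, have the same finite index, and have union $\nu$. Hence $\nu_+=\nu$, and likewise $\nu_-=\nu$. This says that both $\phi$ and $-\phi$ lie in the Bieri–Neumann–Strebel invariant of $G$. Therefore $\nu$ is finitely generated [BNS].

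We now use a theorem of Hillman and Kochloukova [HK; Hi, Chapter 4]: if a closed four-manifold has $\chi=0$, then any infinite cyclic cover with finitely generated fundamental group is a Poincaré duality space of dimension three.

The group $\nu$ maps onto $\mathbb Z^3$ and has a finite-index subgroup with infinite centre, so it has one end. Thus $\pi_2(\tilde M)\cong H^1(\nu;\mathbb Z\nu)=0$. Hence $M$ is aspherical and $\nu$ is a $PD_3$-group.

Recall that $H=\ker(G\to\pi)$, so $\nu/H=\mathbb Z^3$. Let $H'\subset H$ be the finite-index subgroup that centralizes $\gamma$. Then $H'\times\langle\gamma\rangle$ has infinite index in $\nu$. By Strebel's theorem [St], it has cohomological dimension at most two, so $\operatorname{cd}H'\le1$. Since $H$ is torsion-free, the theorems of Serre and Stallings–Swan show that $H$ is free. But $H_1(H;\mathbb F_2)=0$ by Lemma 2.3. So $H$ is trivial and $G=\pi$.

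Now let $M$ denote the original manifold, before passing to finite covers. It is aspherical, and its fundamental group is virtually poly-$\mathbb Z$ of Hirsch length four. Since $b_1(M)\ge2$, this group maps onto $\mathbb Z^2$. The kernel is torsion-free of Hirsch length two, so it is $\mathbb Z^2$ or the Klein bottle group. Orientability of $M$ excludes the latter.

Thus $\pi_1(M)$ is the group of a $T^2$-bundle over $T^2$. A closed aspherical four-manifold with virtually poly-$\mathbb Z$ fundamental group is determined up to homeomorphism by that group [Hi, Theorems 8.1 and 8.2]. This proves Theorem A. ∎

## References

[Bar] D. Baraglia, *The mod 2 Seiberg–Witten invariants of spin structures and spin families*, arXiv:2303.06883.

[Bau] S. Bauer, *Almost complex 4-manifolds with vanishing first Chern class*, J. Differential Geom. 79 (2008).

[BB] C. Bär, W. Ballmann, *Boundary value problems for elliptic differential operators of first order*, Surveys Differ. Geom. 17 (2012).

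[BNS] R. Bieri, W. Neumann, R. Strebel, *A geometric invariant of discrete groups*, Invent. Math. 90 (1987).

[Ch] W. Chen, *Finite group actions on symplectic Calabi–Yau 4-manifolds with $b_1>0$*, arXiv:2002.12849.

[CHP] D. Cristofaro-Gardiner, M. Hutchings, D. Pomerleano, *Torsion contact forms in three dimensions have two or infinitely many Reeb orbits*, Geom. Topol. 23 (2019).

[Do] S. Donaldson, *Some problems in differential geometry and topology*, Nonlinearity 21 (2008).

[Dor] J. Dorfmeister, *Kodaira dimension of fiber sums along spheres*, arXiv:1008.4447.

[FR] E. Fadell, P. Rabinowitz, *Generalized cohomological index theories for Lie group actions with an application to bifurcation questions for Hamiltonian systems*, Invent. Math. 45 (1978).

[FV] S. Friedl, S. Vidussi, *On the topology of symplectic Calabi–Yau 4-manifolds*, J. Topol. 6 (2013).

[Hi] J. Hillman, *Four-manifolds, geometries and knots*, Geom. Topol. Monogr. 5; revised version, arXiv:math/0212142.

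[HK] J. Hillman, D. Kochloukova, *Finiteness conditions and $PD_r$-group covers of $PD_n$-complexes*, Math. Z. 256 (2007).

[IP] E. Ionel, T. Parker, *The Gromov invariants of Ruan–Tian and Taubes*, Math. Res. Lett. 4 (1997).

[Ja] A. Jategaonkar, *Integral group rings of polycyclic-by-finite groups*, J. Pure Appl. Algebra 4 (1974).

[Li1] T.-J. Li, *Symplectic 4-manifolds with Kodaira dimension zero*, J. Differential Geom. 74 (2006).

[Li2] T.-J. Li, *Quaternionic bundles and Betti numbers of symplectic 4-manifolds with Kodaira dimension zero*, Int. Math. Res. Not. (2006).

[Li3] T.-J. Li, *Kodaira dimension in low dimensional topology*, arXiv:1511.04831.

[LL] T.-J. Li, A.-K. Liu, *General wall crossing formula*, Math. Res. Lett. 2 (1995); *The equivalence between SW and Gr in the case where $b^+=1$*, Int. Math. Res. Not. (1999).

[LN] T.-J. Li, Y. Ni, *Virtual Betti numbers and virtual symplecticness of 4-dimensional mapping tori*, Math. Z. 277 (2014).

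[MP] R. Melrose, P. Piazza, *Families of Dirac operators, boundaries and the b-calculus*, J. Differential Geom. 46 (1997).

[MS] J. Morgan, Z. Szabó, *Homotopy K3 surfaces and mod 2 Seiberg–Witten invariants*, Math. Res. Lett. 4 (1997).

[PPS] D. Parise, A. Pigati, D. Stern, *Convergence of the self-dual $U(1)$-Yang–Mills–Higgs energies to the $(n-2)$-area functional*, Comm. Pure Appl. Math. 77 (2024); arXiv:2103.14615.

[RT] T. Rivière, G. Tian, *The singular set of 1-1 integral currents*, Ann. of Math. 169 (2009).

[St] R. Strebel, *A remark on subgroups of infinite index in Poincaré duality groups*, Comment. Math. Helv. 52 (1977).

[Ta] C. H. Taubes, *Seiberg Witten and Gromov invariants for symplectic 4-manifolds*, International Press, 2000.

[Us] M. Usher, *Kodaira dimension and symplectic sums*, Comment. Math. Helv. 84 (2009); arXiv:math/0701617.
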